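\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{OPTIMAL ZERO ESTIMATES FOR ORBITS OF ALGEBRAIC MAPS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Zariski dense orbit of an \'etale endomorphism of an $n$-dimensional complex variety has at most $Cd^n$ points on any proper hypersurface section of degree $d$. The exponent is the best possible for every such orbit. This gives the theorem of Bell, Ghioca and Tucker on the dynamical Mordell--Lang problem its optimal dependence on the degree. The same estimate holds for generic orbits of arbitrary dominant rational maps. It follows that any $N$ points of the orbit impose independent conditions on hypersurfaces of degree $O(N^{1/n})$.

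These results come from a zero estimate for $p$-adic analytic solutions of non-linear algebraic difference equations. It has the optimal exponent of the multiplicity estimates of Nesterenko, Nishioka and Zorin, but it counts all the zeros in a disc. It needs no hypothesis on stable varieties, and its constant is effective and independent of the solution.
\end{abstract}

\section{Introduction}

\subsection{General background}

Let $f_1,\dots,f_n$ be algebraically independent analytic functions of one variable. By linear algebra there is a polynomial $P\ne0$ of degree at most $d$ such that $P(f_1,\dots,f_n)$ has about $d^n/n!$ prescribed zeros. A zero estimate is a bound in the opposite direction, and it is \emph{optimal} when it has the form $Cd^n$.

The best understood case is that of the order of vanishing at one point. Nesterenko~\cite{Ne} obtained the optimal bound for solutions of differential systems with the $D$-property, and Nishioka~\cite{Ni} for solutions of linear Mahler systems. Zorin~\cite{Zo} placed both results in one framework, where the derivation may be replaced by an algebraic morphism. His estimate is conditional on a property of the periodic subvarieties of this morphism, and he drew attention to the resulting connection with algebraic dynamics.

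Counting all the zeros in a disc is a harder problem. For exponential polynomials it was solved by Tijdeman~\cite{Ti}; see Robba~\cite{Ro} for the $p$-adic case. For trajectories of polynomial vector fields we refer to Binyamini~\cite{Bi} and to the recent work of Binyamini and Salant~\cite{BS}.

When the vector field is replaced by a map $f$, the problem becomes a basic question on orbits: \emph{how many of the points $x,f(x),f^2(x),\dots$ can lie on a hypersurface of degree $d$?} The dynamical Mordell--Lang conjecture predicts that, apart from finitely many arithmetic progressions, the number of returns is finite. This was proved by Bell~\cite{Be} for automorphisms of affine varieties and by Bell, Ghioca and Tucker~\cite{BGT} for \'etale maps. Their proofs interpolate the orbit by $p$-adic analytic functions, and do not estimate the number of zeros of these functions.

Bounds are available when the question reduces to linear recurrences or to unit equations. For linear maps over number fields, the bound $Cd^n$ follows from a theorem of van der Poorten and Schlickewei~\cite{PS}. For several classes of monomial maps, Ostafe and Sha~\cite{OS} gave uniform bounds, exponential in a power of the number of monomials of the equation. For general non-linear automorphisms we know of no published bound polynomial in $d$. One obstacle is that $j$ derivations raise the degree of a polynomial by $O(j)$, whereas $j$ iterations may multiply it by an exponential factor. So only a bounded number of iterates can be used, although the returns may be very far apart.

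\subsection{Presentation of results}

Throughout the paper $n\ge2$. A complex point of a variety is \emph{generic} for a rational self-map if it lies on no proper subvariety defined over some fixed finitely generated field of definition of the variety and the map.

\begin{theorem}\label{main}
Let $X$ be an irreducible locally closed subvariety of a complex projective space, of dimension $n$. Let $f$ be a dominant rational self-map of $X$ and let $x\in X(\C)$. Assume that either
\begin{itemize}
\item[(a)] $f$ is an \'etale morphism $X\to X$, for example an automorphism, or
\item[(b)] $x$ is generic.
\end{itemize}
Then there are $m\ge1$ and $C>0$ such that, for every form $P$ of degree $d\ge1$ with complex coefficients, the set
\[
\{k\ge0:\ P(f^k(x))=0\}
\]
is the union of at most $m$ infinite arithmetic progressions of difference $m$ and of at most $Cd^n$ further integers.
\end{theorem}

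If the orbit is Zariski dense, progressions occur only when $P$ vanishes on $X$. Up to constants, every finite subset of the orbit then behaves like a set of points in general position.

\begin{corollary}\label{dense}
In the situation of Theorem~\ref{main}, suppose that the orbit of $x$ is Zariski dense. Then there is $C>0$ with the following properties.
\begin{itemize}
\item[(i)] A hypersurface of degree $d$ not containing $X$ contains at most $Cd^n$ points of the orbit.
\item[(ii)] An irreducible subvariety $Y\subset X$ of codimension $r\ge1$ contains at most $C(\deg Y)^{n/r}$ points of the orbit.
\item[(iii)] Any $N$ points of the orbit impose independent conditions on the forms of each degree $d\ge CN^{1/n}$.
\end{itemize}
\end{corollary}

The forms of degree $d$ restrict to a space of dimension $\asymp d^n$ on $X$. Hence the exponents in (i) and (iii) cannot be improved for any orbit.

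For maps over $\Z$ the estimate is uniform and effective.

\begin{theorem}\label{uniform}
Let $f\in\Z[X_1,\dots,X_n]^n$ have odd Jacobian determinant at every point of $\Z^n$. For example, $f$ may be a polynomial automorphism over $\Z$. Then the conclusion of Theorem~\ref{main} holds for all $x\in\Z^n$, with computable constants $m=m(n)$ and $C=C(n,\deg f)$.
\end{theorem}

For instance, the H\'enon maps $(u,v)\mapsto(v,v^2+b-u)$ have no periodic curves~\cite{BSm}. So, for $b\in\Z$, an infinite orbit of integer points has at most $Cd^2$ points on any plane curve of degree $d$, where $C$ is an absolute constant.

All these statements follow from our principal result, Theorem~\ref{principal}. Here is a simplified version of it.

\begin{theorem}[Zero estimate, simplified version]
Let $\varphi\in\Z_p[X_1,\dots,X_n]^n$ be congruent to the identity modulo $p^6$. Let $F$ be the analytic solution of $F(t+1)=\varphi(F(t))$ on the closed unit disc of $\C_p$ with a given value $F(0)\in\Z_p^n$. If $P\in\C_p[X_1,\dots,X_n]$ has degree $d\ge1$, then $P(F(t))$ either vanishes identically or has at most $C(n,p,\deg\varphi)\,d^n$ zeros in this disc, counted with multiplicities.
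\end{theorem}

Let us describe the proof. If $P$ has many zeros on a trajectory, its norm on the disc $|t|\le r$ grows quickly with $r$. We increase $r$ in small steps. At each step we pass to a trajectory on which $P$ is as large as possible, without losing zeros (Section~\ref{sec:extremal}). A transference lemma shows that the norm of $P$ on this extremal trajectory is close to its absolute value at a place determined by algebraic data, which involve only $n$ iterates of the map (Section~\ref{sec:transference}). Thus the norm of $P$ keeps passing corners of certain Newton polygons, and B\'ezout's theorem limits the speed at which it can do so.

To reach the exponent $n$ we work with two degrees, $d$ and $\Lambda d$. The polynomial $P$ has degree $\Lambda d$, and we change trajectory without changing the norms of the polynomials of degree $d$. This forces the corners to be large. The outcome is a recursion which, up to error terms, reads
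\[
\nu(\Lambda d)\le c\max\bigl((\Lambda d)^n,\ \Lambda^{n-1}\nu(d)\bigr),
\]
where $\nu$ is the maximal number of zeros and $c$ does not depend on $\Lambda$ (Section~\ref{sec:principal}). The applications are derived in Section~\ref{sec:applications}.

Several ideas come from earlier work. The $p$-adic interpolation of orbits is that of~\cite{Be,BGT}, in the form given by Poonen~\cite{Po}. Its use for arbitrary rational maps is due to Amerik~\cite{Am}. Passing from a function with many zeros to an algebraic object of controlled degree is the principle of Philippon's transference lemma, on which~\cite{Zo} rests. Our use of extremal points is akin to Gabrielov's approach to multiplicities~\cite{Ga} and to Yomdin's theory of near-critical values~\cite{Yo}. The losses caused by the residue characteristic are controlled by the methods of Dwork and Robba~\cite{DR1,DR2}.

\section{Framework, definitions and first properties}

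\subsection{General framework}\label{framework}

Fix a prime $p$. Let $\K\supset\C_p$ be an algebraically closed, spherically complete valued field with $|p|=1/p$ and $|\K^\times|=\mathbb R_{>0}$. We write $\OO$ for its valuation ring and $\kk$ for its residue field. A bar denotes reduction, and $\log$ is the logarithm to base $p$. By an \emph{extension} we mean a complete algebraically closed valued field containing $\K$. Tuples carry the maximum norm. Every finite-dimensional ultrametric normed space over $\K$ has an orthonormal basis, which may begin with any given vector of norm $1$.

Let $\T=\K\langle y_1,\dots,y_n\rangle$ be the Tate algebra, with the Gauss norm $\|\cdot\|$, and let $\B$ be its Berkovich spectrum. We fix the following data.
\begin{itemize}
\item A map $\varphi=(\varphi_1,\dots,\varphi_n)\in\T^n$ with $\|\varphi_i-y_i\|\le p^{-6}$. We put $\sigma G=G\circ\varphi$ for $G\in\T$.
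\item Functions $x_1,\dots,x_{n'}\in\T$ of norm at most $1$, with $x_i=y_i$ for $i\le n$.
\end{itemize}
We assume that \emph{the $\varphi_i$ and the $x_i$ are algebraic over $\K(y_1,\dots,y_n)$}. Then so are all the $\sigma^jx_i$, and
\[
Z=\Spec\K[\sigma^jx_i:\ 0\le j\le n,\ 1\le i\le n']
\]
is an irreducible affine variety of dimension $n$. Let $\deg Z$ be its degree in these coordinates, and let $F$ be its function field.

We denote by $V_d\subset\T$ the space of polynomials of degree at most $d$ in $x_1,\dots,x_{n'}$. Discarding redundant functions, we may assume that $1,x_1,\dots,x_{n'}$ is a basis of $V_1$.

The letter $c$ stands for positive constants that are computable from $n$, $p$ and $\deg Z$. Its value may change from one occurrence to the next.

\subsection{Definitions and properties related to trajectories}

The operator $\sigma-1$ has norm at most $p^{-6}$. Hence, as in~\cite{Po}, the series
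\[
\sum_{j\ge0}\binom tj(\sigma-1)^jG=\sum_{i\ge0}a_i(G)\,t^i
\]
converges for $|t|\le p^4$, and $a_i(G)\in\T$ satisfies $\|a_i(G)\|\le p^{-4i}\|G\|$. If $\eta$ is a point of $\B$, or a point of the unit polydisc over an extension, we put
\[
G_\eta(t)=\sum_i a_i(G)(\eta)\,t^i .
\]
For $y\in\OO^n$ and $k\in\mathbb N$ we have $G_y(k)=G(\varphi^k(y))$. Analytic identities valid for all $t\in\mathbb N$ are valid for all $t$. So $G\mapsto G_\eta$ is a ring homomorphism, and $(\sigma G)_\eta(t)=G_\eta(t+1)$.

\begin{definition}
For $2\le s\le3$ put $|G|_{\eta,s}=\max_i|a_i(G)(\eta)|\,p^{is}$. If $G_\eta\ne0$, the \emph{index} $\ind_{\eta,s}G$ is the largest $i$ at which this maximum is attained. It is the number of zeros of $G_\eta$ in the disc $|t|\le p^s$. We define
\[
\nu(d,s)=\sup\{\ind_{\eta,s}G:\ \eta\in\B,\ G\in V_d,\ G_\eta\ne0\}.
\]
\end{definition}

The index is non-decreasing in $s$, and for $s\le s'$ we have
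\begin{equation}\label{growth}
(s'-s)\ind_{\eta,s}G\le\log|G|_{\eta,s'}-\log|G|_{\eta,s}\le(s'-s)\ind_{\eta,s'}G .
\end{equation}
We call $\eta\in\B$ \emph{faithful} if no non-zero element of $\T$ vanishes at $\eta$. In this case $|\cdot|_{\eta,s}$ defines an absolute value on $F$. The points of the Shilov boundary of an affinoid domain in $\B$ are faithful.

\begin{lemma}\label{finite}
The number $\nu(d,s)$ is finite, and it is attained at a faithful point.
\end{lemma}

\begin{proof}
Take a basis $(G_l)$ of $V_d$ and new variables $u_l$, and put $A_i=\sum_lu_la_i(G_l)\in\T\langle u\rangle$. The ideal of all the $A_i$ is closed and is generated by $A_0,\dots,A_e$ for some $e$. By the open mapping theorem, $A_i=\sum_{j\le e}B_{ij}A_j$ with $\|B_{ij}\|=O(p^{-4i})$. At every point we therefore have $|A_i|p^{3i}\le O(p^{-i})\max_{j\le e}|A_j|$, and this bounds the index.

Suppose that $\ind_{\eta,s}G=\iota$. The conditions $|a_\iota(G)|\ge|a_\iota(G)(\eta)|$ and $|a_i(G)|p^{is}\le|a_\iota(G)|p^{\iota s}$, for $i<\iota$, define a non-empty affinoid domain. The index of $G$ is at least $\iota$ at each of its Shilov points.
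\end{proof}

\subsection{Properties related to elimination}

An irreducible projective variety $Y$ of dimension $m$ has Hilbert function $H_Y$ satisfying
\begin{equation}\label{hilbert}
\binom{d+m}{m}\le H_Y(d)\le\deg Y\binom{d+m}{m}.
\end{equation}
The upper bound is due to Chardin~\cite{Ch}. In particular,
\begin{equation}\label{dim}
d^n/n!+n\le\dim V_d\le c\,d^n .
\end{equation}
We shall also use the classical fact that $\deg Y\ge e-m+1$ if $Y$ spans a linear space of dimension~$e$.

\begin{lemma}\label{bezout}
Let $S$ be a geometrically integral affine variety of dimension $m$ over a field $E$ of characteristic $0$. Let $g_0,\dots,g_m\in E(S)$, where $g_i$ is a quotient of polynomials of degree at most $d_i$, and $g_1,\dots,g_m$ are algebraically independent. Let $R\in E[X_0,\dots,X_m]$ be the characteristic polynomial of $g_0$ over $E(g_1,\dots,g_m)$, made primitive. Then $R$ is a power of the irreducible relation between the $g_i$. If $R$ involves $X_i$, then up to a factor free of $X_i$ it is the characteristic polynomial of $g_i$ over the field generated by the other functions. Moreover,
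\[
\deg_{X_i}R\le\deg S\prod_{j\ne i}d_j .
\]
\end{lemma}

\begin{proof}
The exponent of the irreducible relation is $[E(S):E(g_0,\dots,g_m)]$, which is symmetric in the $g_i$. This gives the first two assertions. If $R$ involves $X_i$, then $\deg_{X_i}R$ is the number of points in a general fibre of $(g_j)_{j\ne i}$. We conclude by B\'ezout's inequality.
\end{proof}

\subsection{Properties related to ultrametric analysis}

The first lemma is a difference analogue of the Wronskian estimate of~\cite{DR2}.

\begin{lemma}\label{casorati}
Let $r\ge4$. Let $g_1,\dots,g_m$ be vectors, each consisting of $e$ polynomials in $t$ of degree less than $M$ over an extension. Suppose that they are orthonormal for the Gauss norm of radius $r$. Then the matrix with rows
\[
\bigl(g_l(t),g_l(t+1),\dots,g_l(t+m-1)\bigr),\qquad 1\le l\le m,
\]
has an $m\times m$ minor of norm at least $(2^mreM)^{-m^2}$.
\end{lemma}

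\begin{proof}
Choose $\varpi\in\K$ with $|\varpi|=r$. First let $u$ be a rational function of norm $1$ whose reduction is a non-constant function of $t/\varpi$ of degree at most $M$. We claim that
\begin{equation}\label{difference}
|u(t+1)-u(t)|\ge(rM)^{-1}.
\end{equation}
Write $u(t+h)=\sum_ju_j(t)h^j$. Then $|u_j|\le r^{-j}$, and the hypothesis on the reduction gives equality for some $j$ with $1\le j\le M$. Since $ju_j=u_1^{(j-1)}/(j-1)!$, we have $|ju_j|\le r^{1-j}|u_1|$ for all $j\ge1$. As $|j|\ge1/j$, it follows that $|u_1|\ge(rM)^{-1}$, and that $|u_j|<|u_1|$ for all $j\ge2$. This proves~\eqref{difference}.

Next we show by induction on $m$ that scalar polynomials of degree at most $M$ satisfy
\[
\bigl|\det\bigl(g_l(t+j)\bigr)_{1\le l\le m,\ 0\le j<m}\bigr|\ge(2^mrM)^{-m^2}\,\|g_1\wedge\dots\wedge g_m\| .
\]
After a change of basis we may assume that the $g_l$ are orthonormal. Put
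\[
\Theta g=g(t+1)g_1(t)-g(t)g_1(t+1).
\]
Applying~\eqref{difference} to $g/g_1$, we get $|\Theta g|\ge|g|/(rM)$ on the span of $g_2,\dots,g_m$. Hence $\|\Theta g_2\wedge\dots\wedge\Theta g_m\|\ge(rM)^{1-m}$. The determinants attached to $g_1,\dots,g_m$ and to $\Theta g_2,\dots,\Theta g_m$ differ only by factors $g_1(t+j)^{\pm1}$, which have norm $1$. Since $\deg\Theta g_l\le2M$, the induction hypothesis gives the inequality.

Finally, replace each vector $(h_0,\dots,h_{e-1})$ by the polynomial $\sum_i(t/\varpi)^{iM}h_i$. This is an isometry into the polynomials of degree less than $eM$. The resulting determinant is a combination, with coefficients of norm at most $1$, of the minors in the statement.
\end{proof}

\begin{lemma}[Dwork, Robba, van der Poorten]\label{split}
Let $G(X,Y)$ be a polynomial over an extension, where $X=(X_1,\dots,X_j)$ and $1\le\deg_YG\le e$. Suppose that the discriminant and the non-zero coefficients of $G$ with respect to $Y$ have no zero in the ball $\|X-a\|<\rho$. Then, on the ball $\|X-a\|<\rho/(p^2e)$, all the roots of $G$ in $Y$ are given by analytic functions of $X$, each of constant absolute value.
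\end{lemma}

\begin{proof}
For $j=1$ and over $\C_p$, the formal roots at $a$ converge in the disc of radius $\rho/(ep^{1/(p-1)})$. This is proved in~\cite{DR1} and \cite[Theorem~3]{DP}; see also~\cite[Section~4]{BB}. The Newton polygon of $G$ in $Y$ is constant on the disc. So a root takes finitely many absolute values, and therefore only one.

Restricting to the lines through $a$, we see that for any $j$ the homogeneous parts $\psi_i$ of a formal root satisfy $\|\psi_i\|\,(p^{-\kappa}\rho)^i\le|\psi_0|$, where $\kappa=1+\lceil\log e\rceil$. For fixed $i$, $j$, $e$ and $\deg G$ this is a first-order statement. By the completeness of the theory of algebraically closed valued fields of characteristic $(0,p)$, it holds over every extension. The lemma follows.
\end{proof}

\section{Extremal trajectories}\label{sec:extremal}

In this section and the next we fix $s\in[2,3]$, an element $\varpi\in\K$ with $|\varpi|=p^s$, a faithful point $\eta$, integers $1\le d\le D$, and a non-zero $P\in V_D$.

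We also fix a basis $Q=(Q_1,\dots,Q_N)$ of $V_d$ such that $|Q_l|_{\eta,s}\le1$ and such that the $\OO$-module spanned by $Q$ contains $y_1,\dots,y_n$. Two choices will be used: an orthonormal basis for $|\cdot|_{\eta,s}$, and, when $d=1$, the basis $(1,x_1,\dots,x_{n'})$.

Put $\iota=\ind_{\eta,s}P$. Let $\beta$ be the family of all the functions
\[
a_i(Q_l)\,\varpi^i,\qquad \frac{a_i(P)\,\varpi^i}{a_\iota(P)\,\varpi^\iota}\qquad(i\ge0,\ 1\le l\le N).
\]
Thus $\beta(y)$ lists the coefficients, with respect to $t/\varpi$, of the vector
\[
\Gamma_y=(Q_{1,y},\dots,Q_{N,y},\widehat P_y),\qquad \widehat P_y=\frac{P_y}{a_\iota(P)(y)\,\varpi^\iota}.
\]
This vector forgets the size of $P$. Property (c) below says that, once this size has been maximized, $\Gamma_y$ still moves in $n$ independent directions at every scale.

\begin{lemma}\label{extremal}
There are an affinoid domain $U\subset\B$ and a faithful point $\eta'\in U$ with the following properties.
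\begin{itemize}
\item[(a)] On $U$ we have $\|\beta\|\le1$, and $|a_\iota(P)|$ is constant and at least $|a_\iota(P)(\eta)|$.
\item[(b)] Every polynomial relation over $\kk$ between the reductions of the functions $\beta$ at $\eta'$ also holds at $\eta$.
\item[(c)] Let $\K'$ be an extension, $y\in U(\K')$, and $\varrho\in\K$ with $0<|\varrho|<1$. Divide the set
\[
\{y'\in U(\K'):\ \|\beta(y')-\beta(y)\|\le|\varrho|\}
\]
into finitely many classes. Then some class contains points $y^0,\dots,y^n$ such that the vectors $(\beta(y^l)-\beta(y^0))/\varrho$, for $1\le l\le n$, are orthonormal.
\end{itemize}
\end{lemma}

\begin{proof}
Write $a=a_\iota(P)$. On the domain $|a|\ge|a(\eta)|$ the members of $\beta$ tend uniformly to $0$. So the conditions $|a|\ge|a(\eta)|$ and $\|\beta\|\le1$ define an affinoid domain $U_0$, which contains $\eta$. For $\omega\in U_0$ let $\mathfrak p_\omega$ be the prime ideal of relations over $\kk$ between the reductions of the functions $\beta$ at $\omega$.

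The Shilov boundary of $U_0$ is finite. Choose a polynomial $g$ over $\OO$ such that $\bar g\notin\mathfrak p_\eta$, while $\bar g\in\mathfrak p_\omega$ for each Shilov point $\omega$ with $\mathfrak p_\omega\not\subset\mathfrak p_\eta$. The domain $U_1=\{|g(\beta)|=1\}\subset U_0$ contains $\eta$. Its Shilov points are those Shilov points of $U_0$ that belong to it \cite[7.2.6]{BGR}, \cite[2.4.4]{Ber}. All of them satisfy (b). Let $\eta'$ be one at which $|a|$ attains its maximum on $U_1$. Write this maximum as $|\gamma|$ with $\gamma\in\K$, and put
\[
U=\{\omega\in U_1:\ |a(\omega)|\ge|\gamma|\}.
\]
Then (a) and (b) hold.

The coordinates $y_i=a_0(y_i)$ are $\OO$-linear combinations of members of $\beta$. Hence finitely many members of $\beta$, together with $1/g(\beta)$ and $u=\gamma/a$, are affinoid generators of the algebra of $U$.

The set in (c) consists of the $\K'$-points of a non-empty affinoid domain of dimension $n$. Let $\mathcal A$ be its algebra, and put $b=(\beta-\beta(y))/\varrho$. Since $|\varrho|<1$, the function $1/g(\beta)$ is a convergent power series in $b$ with integral coefficients. So finitely many members of $b$, together with $u$, are affinoid generators of $\mathcal A$. By \cite[6.3.5]{BGR}, the reduction $\bar{\mathcal A}$ is finite over $\kk'[\bar b,\bar u]$, where $\kk'$ is the residue field of $\K'$.

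By the choice of $\gamma$ we have $|u|=1$ everywhere on $U$. Thus $\bar u^{-1}\in\bar{\mathcal A}$ is integral over $\kk'[\bar b,\bar u]$. Multiplying an equation of integral dependence by a high power of $\bar u^{-1}$, we see that $\bar u^{-1}$ is integral over $\kk'[\bar b]$. Therefore the image of $\Spec\bar{\mathcal A}$ under $\bar b$ has dimension $n$.

Every closed point of $\Spec\bar{\mathcal A}$ is the reduction of a $\K'$-point. Hence the image under $\bar b$ of one of the classes has Zariski closure of dimension $n$. This image contains $n+1$ affinely independent points, which proves (c).
\end{proof}

\begin{remark}\label{monotone}
By (a), we have $|P|_{\eta',s}\ge|P|_{\eta,s}$ and $\ind_{\eta',s}P\ge\ind_{\eta,s}P$. Suppose that $Q$ is orthonormal for $|\cdot|_{\eta,s}$. By (b), the reductions of the $Q_l$ remain linearly independent over $\kk$ at $\eta'$, and their degrees in $t$ do not drop. So $|\cdot|_{\eta',s}$ and $|\cdot|_{\eta,s}$ coincide on $V_d$, and the largest index of an element of $V_d$ does not decrease.
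\end{remark}

\section{A transference lemma}\label{sec:transference}

We keep the notation of Section~\ref{sec:extremal}. Let $\delta>0$ satisfy $s+\delta\le3$, and let
\begin{equation}\label{H}
H\ge\max\bigl(H_0,\ D,\ \delta^{-1},\ \nu(D,s+\delta)\bigr),
\end{equation}
where $H_0$ is a sufficiently large constant, computable from $n$, $p$ and $\deg Z$. Let $\zeta=(\zeta_1,\dots,\zeta_J)$ be the following family of elements of $F$:
\[
\sigma^jQ_l\quad(0\le j\le n,\ 1\le l\le N),\qquad z_j=\frac{\sigma^jP}{P}\quad(1\le j\le n).
\]
Put $Z'=\Spec\K[\zeta]$. Note that $P\in\K[\zeta]$, and that $Z'$ and $Z$ are isomorphic outside $P=0$.

\begin{theorem}[Transference lemma]\label{transfer}
There is an absolute value $|\cdot|_v$ on $F$, extending that of $\K$, such that:
\begin{itemize}
\item[(i)] $\|\zeta\|_v\le1$, and the reductions of the $\zeta_i$ generate a field of transcendence degree $n$ over $\kk$;
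\item[(ii)] every polynomial relation over $\kk$ between these reductions also holds between the reductions with respect to $|\cdot|_{\eta',s}$;
\item[(iii)] $\bigl|\log|P|_v-\log|P|_{\eta',s}\bigr|\le cD^{n}\log H$.
\end{itemize}
If $Q$ is orthonormal, then $D^n$ can be replaced by $D^{n-1}$ in {\rm(iii)}.
\end{theorem}

Choose an extension $\K'$ and a point $y^*\in U(\K')$ above $\eta'$. Put
\[
\Omega=\{y\in U(\K'):\ \|\beta(y)-\beta(y^*)\|<1\}.
\]
Choose a further extension $\LL$ containing an element $\tau$ such that $|g(\tau)|$ is the Gauss norm of radius $p^s$ for all $g\in\K'[t]$. For $y\in\Omega$, the homomorphism $G\mapsto G_y(\tau)$ defines a point $\zeta(y)\in Z'(\LL)$. Its coordinates are the numbers $Q_{l,y}(\tau+j)$ and $\widehat P_y(\tau+j)/\widehat P_y(\tau)$. Since $|\widehat P_y(\tau)|=1$, we have
\begin{equation}\label{lipschitz}
\|\zeta(y)\|\le1,\qquad\|\zeta(y)-\zeta(y')\|\le\|\beta(y)-\beta(y')\|,\qquad|P_y(\tau)|=|P|_{\eta',s}.
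\end{equation}
In particular, all the points $\zeta(y)$ have the same reduction, namely the reduction of $\zeta$ with respect to $|\cdot|_{\eta',s}$. Set
\[
\theta=\bigl(2^{n+1}p^3(N+1)H^3\bigr)^{-(n+1)^2}\ge H^{-c}.
\]

\begin{lemma}\label{secants}
Suppose that $p^{-H}/\theta<|\varrho|<\theta$. Let $y^0,\dots,y^n\in\Omega$ be such that the vectors $(\beta(y^l)-\beta(y^0))/\varrho$ are orthonormal. Then the matrix with rows $(\zeta(y^l)-\zeta(y^0))/\varrho$, for $1\le l\le n$, has an $n\times n$ minor of absolute value at least $\theta$.
\end{lemma}

\begin{proof}
By~\eqref{growth} and~\eqref{H}, every $G\in V_D$ satisfies $|a_i(G)(y)|p^{is}\le p^{-\delta(i-H)}|G|_{y,s}$. So the coefficients of $\Gamma_y$ of degree $i\ge H^3$ have absolute value at most $p^{-H}$.

The $n+1$ vectors
\[
(0,\dots,0,\widehat P_{y^0}),\qquad(\Gamma_{y^l}-\Gamma_{y^0})/\varrho\quad(1\le l\le n)
\]
are orthonormal. Indeed, the coefficient of degree $\iota$ in the last component is $1$ for the first vector and $0$ for the others. Removing the terms of degree at least $H^3$ changes these vectors by less than $\theta$. By Lemma~\ref{casorati}, the matrix of their values at $\tau,\dots,\tau+n$ has a maximal minor of absolute value at least $\theta$.

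Use the entry $\widehat P_{y^0}(\tau)$ of the first row to clear its column. The other $n$ rows then have an $n\times n$ minor of absolute value at least $\theta$. Their entries are the components of $(\zeta(y^l)-\zeta(y^0))/\varrho$, except that the components $z_j$ are multiplied by $\widehat P_{y^l}(\tau)$. These factors differ from the unit $\widehat P_{y^0}(\tau)$ by at most $|\varrho|<\theta$, and the lemma follows.
\end{proof}

\begin{lemma}\label{ball}
There are $y\in\Omega$ and $\rho\in[H^{-c},1)$ such that $|P|$ takes only finitely many values on the subset $\|\zeta-\zeta(y)\|<\rho$ of the Berkovich space of $Z'_\LL$.
\end{lemma}

\begin{proof}
Let $e_n$ be a sufficiently large integer of size at most $H^c$; we specify it at the end of the proof. For $0\le j<n$, put $e_j=3Je_{j+1}^2$. Starting from $\rho_0=1$, define
\[
\rho_j'=\frac{\rho_j}{p^2e_{j+1}},\qquad|\varrho_j|=\frac{\theta\rho_j'^2}{2},\qquad\rho_{j+1}=|\varrho_j|^2,
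\]
with $\varrho_j\in\K$. All these numbers are at least $H^{-c}$. So Lemma~\ref{secants} applies to each $\varrho_j$ if $H_0$ is large.

Call a set $I\subset\{1,\dots,J\}$ of cardinality $j$ \emph{free} if it has the following property. For each non-zero $G\in\LL[X_I]$ of degree at most $e_j$, there is $y\in\Omega$ such that $G$ has no zero in the ball $\|X_I-\zeta_I(y)\|<\rho_j$. The empty set is free. We claim that every free set $I$ of cardinality $j<n$ lies in a free set of cardinality $j+1$.

Suppose not. Then for each $i\notin I$ there is a non-zero squarefree polynomial $G_i(X_I,X_i)$ of degree at most $e_{j+1}$ which, for every $y\in\Omega$, has a zero at distance less than $\rho_{j+1}$ from $(\zeta_I(y),\zeta_i(y))$. Since $I$ is free, $G_i$ involves $X_i$. Form the product, over all $i\notin I$, of the discriminant and the non-zero coefficients of $G_i$ with respect to $X_i$. Its degree is at most $e_j$. So it has no zero in the open ball of radius $\rho_j$ about $a=\zeta_I(y)$, for some $y\in\Omega$. By Lemma~\ref{split}, the roots of all the $G_i$ are analytic, and of constant absolute value, on the open ball of radius $\rho_j'$ about $a$.

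Let $y'\in U(\K')$ satisfy $\|\beta(y')-\beta(y)\|\le|\varrho_j|$. Then $y'\in\Omega$ and $\|\zeta_I(y')-a\|\le|\varrho_j|$. For $i\notin I$, a zero of $G_i$ within $\rho_{j+1}$ of $(\zeta_I(y'),\zeta_i(y'))$ lies on the graph of a root $\psi_i$, and $|\psi_i|\le1$. Let $\ell_i$ be the Taylor polynomial of degree $1$ of $\psi_i$ at $a$. Cauchy's inequalities give
\begin{equation}\label{flat}
\bigl|\zeta_i(y')-\ell_i(\zeta_I(y'))\bigr|\le\max\Bigl(\frac{\rho_{j+1}}{\rho_j'},\ \frac{|\varrho_j|^2}{\rho_j'^2}\Bigr)=\frac{\theta|\varrho_j|}{2}.
\end{equation}
Divide the points $y'$ into classes according to the chosen roots $(\psi_i)_{i\notin I}$. Take $y^0,\dots,y^n$ in one class as in Lemma~\ref{extremal}(c). The $n$ vectors $(\zeta(y^l)-\zeta(y^0))/\varrho_j$ have norm at most $1$. By~\eqref{flat}, they lie within $\theta/2$ of a linear space of dimension $j<n$. So all their $n\times n$ minors have absolute value at most $\theta/2$. This contradicts Lemma~\ref{secants} and proves the claim.

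Hence there is a free set $I$ of cardinality $n$. If the functions $\zeta_I$ were algebraically dependent, Lemma~\ref{bezout} would give a relation between them of degree at most $cD^n$. This relation would vanish at every $\zeta_I(y)$, which is impossible when $e_n\ge cD^n$. So we may apply Lemma~\ref{bezout} to $P$ and $\zeta_I$. We obtain a polynomial $R(X_0,X_I)$, and the product of its non-zero coefficients with respect to $X_0$ has degree at most $cD^{2n}$. We take $e_n$ larger than this bound. Then, for some $y\in\Omega$, all these coefficients have constant absolute value on the ball $\|X_I-\zeta_I(y)\|<\rho_n$. The Newton polygon of $R$ in $X_0$ is constant on this ball, and the lemma holds with $\rho=\rho_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
Take $y$ and $\rho$ from Lemma~\ref{ball}, and put $a=\zeta(y)$. We shall reach $v$ along a path that starts at $a$ and lies in a subvariety $S\subset Z'_\LL$ of dimension $m$.

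In the general case we take $S=Z'_\LL$ and $m=n$. Suppose that $Q$ is orthonormal. Choose $\xi\in\K+\K y_1$ such that $1,\xi$ are orthonormal for $|\cdot|_{\eta',s}$. Then $\xi$ is an $\OO$-linear combination of the $Q_l$. The reduction of $\xi(a)$ does not belong to $\kk$, so it is transcendental over $\kk$. In this case we let $S$ be an irreducible component of $\{\xi=\xi(a)\}$ through $a$, and $m=n-1$. In both cases, outside $P=0$, the variety $S$ corresponds to a subvariety of $Z_\LL$ of degree at most $\deg Z$.

Let $\varrho$ denote either $1$ or a fixed element of absolute value $\rho$. Let $\bar S_\varrho$ be the zero set of the reductions of the integral polynomials that vanish on $(S-a)/\varrho$. It has dimension at most $m$. Choose an integral linear map $\Pi:\LL^J\to\LL^m$ such that $\ker\bar\Pi\cap\bar S_\varrho$ is finite for both values of $\varrho$, and such that $\pi=\Pi(\zeta-a)$ is a finite morphism on $S$. A general $\Pi$ has these properties.

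Over a larger extension, take $u=(u_1,\dots,u_m)$ of norm $1$, with reductions algebraically independent over the residue field of $\LL$. The inverse image under $\pi$ of the line $\{Tu\}$ contains an irreducible curve through $a$, finite over this line. Segments of the Berkovich line lift along a finite morphism from a smooth curve, with any prescribed initial point; see \cite[Section~3.2]{Ber}. Applying this to the normalization of our curve, we get a continuous path $v_r$, $0\le r\le1$, such that $v_0=a$ and $v_r$ lies over the Gauss point of the disc $|T|\le r$.

For both values of $\varrho$, we claim that
\begin{equation}\label{inside}
\|\zeta-a\|_{v_r}<|\varrho|\qquad\text{for }r<|\varrho|.
\end{equation}
Otherwise let $r_0<|\varrho|$ be the first value at which equality holds. The reduction of $(\zeta-a)/\varrho$ at $v_{r_0}$ is a non-zero point of the finite set $\ker\bar\Pi\cap\bar S_\varrho$. Reducing to a given closed point is an open condition. So equality also holds slightly before $r_0$, a contradiction.

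We show that $v=v_1$ has the required properties. By~\eqref{inside}, $\|\zeta\|_v\le1$. The reductions of $\pi_1,\dots,\pi_m$ at $v$ are algebraically independent over the residue field of $\LL$. When $m=n-1$, the field $\kk(\bar\zeta)$ contains in addition the transcendental element $\overline{\xi(a)}$ of that residue field. So in both cases $\kk(\bar\zeta)$ has transcendence degree $n$. In particular, $v$ has trivial kernel on $\K[\zeta]$ and defines an absolute value on $F$. This proves (i).

Let $G$ be a polynomial over $\OO$ with $|G(\zeta)|_v<1$. The same inequality holds at $v_r$ for some $r<1$. By~\eqref{inside} it holds at $a$. This proves (ii).

By~\eqref{inside}, Lemma~\ref{ball} and continuity, $|P|_{v_r}$ is constant for $0\le r\le\rho$. By~\eqref{lipschitz}, its value there is $|P|_{\eta',s}$. The $\pi_i$ are quotients of polynomials of degree at most $2D$ in the coordinates of $Z$. So Lemma~\ref{bezout} gives a non-trivial relation $\sum_lR_l(T)P^l=0$ on our curve, with $R_0\ne0$ and $\deg R_l\le cD^m$. For each $r>0$, two non-zero terms of this sum have the same absolute value at $v_r$. Hence
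\[
\log|P|_{v_r}=\frac{\log|R_l|_{v_r}-\log|R_{l'}|_{v_r}}{l'-l}
\]
for some $l\ne l'$. Each of the finitely many possible right-hand sides is a piecewise affine function of $\log r$, with slopes bounded by $cD^m$ in absolute value. The left-hand side is continuous. It therefore varies by at most $cD^m\log(1/\rho)$ on $[\rho,1]$. This proves (iii) and the last assertion.
\end{proof}

\section{Principal result}\label{sec:principal}

\begin{theorem}[Zero estimate]\label{principal}
In the framework of Subsection~\ref{framework}, there is a constant $C$, computable from $n$, $p$ and $\deg Z$, such that $\nu(d,2)\le Cd^n$ for all $d\ge1$. In particular, for $P\in V_d$ and $y\in\OO^n$, the function $P_y(t)$ either vanishes identically or has at most $Cd^n$ zeros in the disc $|t|\le p^2$, counted with multiplicities.
\end{theorem}

We shall deduce this theorem at the end of the section from a recursion on the degree, Proposition~\ref{recursion}. The following lemma starts the recursion.

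\begin{lemma}\label{linear}
We have $\nu(1,5/2)\le c$.
\end{lemma}

\begin{proof}
Let $2\le s<3$ and $\delta=(3-s)/4$. Put $H=\max(H_0,\delta^{-1},\nu(1,s+2\delta))$, and let $L=c\log H$ be the bound in Theorem~\ref{transfer}(iii) for $D=1$. Suppose that $\nu=\nu(1,s)>0$. Take $P\in V_1$ and a faithful $\eta_0$ with $\ind_{\eta_0,s}P=\nu$.

Put $s_i=s+2Li/\nu$. As long as $s_i\le s+\delta$, apply Lemma~\ref{extremal} to $(\eta_{i-1},s_i)$ with $Q=(1,x_1,\dots,x_{n'})$. This gives a point $\eta_i$, and Theorem~\ref{transfer} gives an absolute value $v_i$. By~\eqref{growth} and Remark~\ref{monotone}, $\log|P|_{\eta_i,s_i}$ grows by at least $2L$ at each step. So a given absolute value occurs at most twice among the $v_i$.

Here the family $\zeta$ does not depend on $i$, and it has at most $c$ members. Each $v_i$ extends the Gauss absolute value of a field generated by $n$ algebraically independent members of $\zeta$. The degree of $F$ over such a field is at most $\deg Z$. So there are at most $c$ possibilities for $v_i$, and hence at most $c$ steps. This means that $\nu(1,s)\le c\delta^{-1}\log H$.

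The number $K=\sup_s(3-s)^2\nu(1,s)$ is finite by Lemma~\ref{finite}, and $H\le c(1+K)\delta^{-2}$. We get $K\le c\log(2+K)$, whence $K\le c$.
\end{proof}

In the recursion the Newton polygons will move from one step to the next. The following lemma accounts for this.

\begin{lemma}\label{convex}
Let $L>0$. Let $q_1,\dots,q_M$ be convex piecewise affine functions on $\mathbb R$, with slopes in $[0,B]$, such that $q_i-E\le q_{i+1}\le q_i$. Let $\lambda_1,\dots,\lambda_M$ satisfy $\lambda_{i+1}\ge\lambda_i+2L$. Suppose that, for $M'$ values of $i$, the slope of $q_i$ jumps by at least $\mu$ at a point of $[\lambda_i-L,\lambda_i+L]$. Then
\[
M'\mu\le2B+ME/L .
\]
\end{lemma}

\begin{proof}
Put $b_i^-=q_i(\lambda_i)-q_i(\lambda_i-2L)$ and $b_i^+=q_i(\lambda_i+2L)-q_i(\lambda_i)$. These numbers lie in $[0,2LB]$. We have $b_i^+-b_i^-\ge0$ for all $i$, and $b_i^+-b_i^-\ge\mu L$ for $M'$ values of $i$. By convexity,
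\[
b_{i+1}^-\ge q_{i+1}(\lambda_i+2L)-q_{i+1}(\lambda_i)\ge b_i^+-E .
\]
Summing over $i$, we get $M'\mu L\le2LB+ME$.
\end{proof}

\begin{proposition}\label{recursion}
Let $d,\Lambda\ge1$ be integers and $D=\Lambda d$. Let $2\le s<s+2\delta\le5/2$, and put $H=\max(H_0,D,\delta^{-1},\nu(D,s+2\delta))$. Then
\[
\nu(D,s)\le c_1\max\Bigl(D^n,\ \ \Lambda^{n-1}\nu(d,s+2\delta),\ \ \Lambda^{n-1}D^{n-1}\delta^{-1}\log^2H\Bigr),
\]
where $c_1$ is computable from $n$, $p$ and $\deg Z$. In particular, $c_1$ does not depend on $\Lambda$.
\end{proposition}

\begin{proof}
We may suppose that $\nu=\nu(D,s)>0$. Take $P\in V_D$ and a faithful $\eta_0$ with $\ind_{\eta_0,s}P=\nu$. Let $L=cD^{n-1}\log H$ be the bound of Theorem~\ref{transfer} for orthonormal bases. Put $\Delta=2L/\nu$ and $s_i=s+i\Delta$.

\smallskip
\emph{Step 1: a chain of extremal trajectories.} For $i\ge1$, and as long as $s_i\le s+\delta$, let $\|\cdot\|_i$ be the restriction of $|\cdot|_{\eta_{i-1},s_i}$ to $V_d$. Let $Q^{(i)}$ be an orthonormal basis for this norm. Lemma~\ref{extremal}, applied to $(\eta_{i-1},s_i)$ and $Q^{(i)}$, gives a point $\eta_i$. Theorem~\ref{transfer} gives an absolute value $v_i$.

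Put $\lambda_i=\log|P|_{\eta_i,s_i}$, and let $T_i$ be the largest index of an element of $V_d$ at $(\eta_i,s_i)$. By~\eqref{growth} and Remark~\ref{monotone},
\begin{equation}\label{chain}
\lambda_{i+1}\ge\lambda_i+2L,\qquad T_i\le T_{i+1}\le\nu(d,s+2\delta),\qquad\|\cdot\|_i\le\|\cdot\|_{i+1}\le p^{\Delta T_{i+1}}\|\cdot\|_i .
\end{equation}

Put $M=2^{n+2}n!\,\Lambda^{n-1}\deg Z$. If the chain has fewer than $M(\log_2H+3)$ terms, then $\delta/\Delta\le cM\log H$, and $\nu$ is bounded by the third term in the statement. Otherwise, since the integers $T_i$ are non-decreasing and at most $H$, there is a block of $M$ consecutive indices on which
\[
T/2\le T_i\le T
\]
for some $T\le\nu(d,s+2\delta)$. From now on $i$ runs through this block.

\smallskip
\emph{Step 2: the reductions have large degree.} Let $Y_i$ be the affine variety over $\kk$ whose generic point is the reduction of $(\sigma^jQ^{(i)}_l)_{j,l}$ at $v_i$. By Theorem~\ref{transfer}(ii), the $N$ coordinates $\bar Q^{(i)}_l$ are linearly independent on $Y_i$. So $Y_i$ has positive dimension and spans an affine space of dimension at least $N-1$. By~\eqref{dim},
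\begin{equation}\label{heavy}
\deg Y_i\ge N-n\ge d^n/n!\,.
\end{equation}
If $Y_i$ is a curve, we also have
\begin{equation}\label{heavycurve}
\deg Y_i\ge T_i/c .
\end{equation}
To see this, assume that $T_i\ge1$. By Theorem~\ref{transfer}(ii), reduction at $(\eta_i,s_i)$ gives a polynomial map of degree $T_i$ from the affine line to $Y_i$, defined over the residue field of $\eta_i$. Let $e$ be the degree of the corresponding extension of function fields. Then $T_i\le e\deg Y_i$. Choose $\xi\in V_1$ such that $1,\xi$ are orthonormal for $\|\cdot\|_i$. Its reduction is a non-constant function on $Y_i$. Hence $e\le\ind_{\eta_i,s_i}\xi\le c$ by Lemma~\ref{linear}, which proves~\eqref{heavycurve}.

By Theorem~\ref{transfer}(i), there is a set $I\subset\{1,\dots,n\}$ of cardinality $n-\dim Y_i$ such that the reductions of the $z_j$, $j\in I$, are algebraically independent over $\kk(Y_i)$. Fix a set $I$ that occurs for at least $M/2^n$ indices of the block, and call these indices \emph{marked}. Put $h=n-|I|\ge1$, and let $\mu$ be the least value of $\deg Y_i$ over the marked indices.

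\smallskip
\emph{Step 3: Newton polygons.} Put $W=V_d^{n+1}$. For $w=(G_0,\dots,G_n)\in W$ write $[w]=\sum_j\sigma^jG_j$. Let $w_1,\dots,w_h$ be elements of $W$ whose coordinates form a family $u$ of indeterminates. Consider the extension
\[
F(u)\ \supset\ F_0=\K\bigl(u,\ [w_1],\dots,[w_h],\ (z_j)_{j\in I}\bigr).
\]
It does not depend on the choice of a basis of $V_d$.

Let $i$ be marked. Take the coordinates $u$ with respect to $Q^{(i)}$, and extend $v_i$ to $F(u)$ by the Gauss norm. The reductions of $[w_1],\dots,[w_h]$ give a generic linear projection of $Y_i$. So the displayed generators of $F_0$ have algebraically independent reductions. It follows that $F(u)/F_0$ is finite, that $v_i$ restricts to the Gauss absolute value on $F_0$, and that its residue degree over $F_0$ is at least $\deg Y_i$.

Let $R=\sum_lR_l\,X_0^l$ be the characteristic polynomial of $P$ over $F_0$, made primitive over $\K[u,X_1,\dots,X_n]$. Here $X_1,\dots,X_h$ correspond to $[w_1],\dots,[w_h]$. By Lemma~\ref{bezout},
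\[
\deg_{X_0}R\le d^hD^{n-h}\deg Z\le B:=\Lambda^{n-1}d^n\deg Z .
\]
For $j\le h$, the degree of $R$ in the coordinates of $w_j$ is at most $\deg_{X_j}R$. Indeed, if $R$ does not involve $X_j$, then it does not involve $w_j$. Otherwise, up to a factor free of $X_j$ and $w_j$, it is the product of the forms $X_j-[w_j](a)$ over the points $a$ of the generic fibre of the other $n$ functions. So the total degree of $R$ in $u$ is at most
\[
A:=n\,d^{h-1}D^{n-h+1}\deg Z .
\]

For every $i$ in the block, let $\|R_l\|_i$ be the supremum of $|R_l|$ for $\|w_j\|_i\le1$ and $|X_j|\le1$. This is the Gauss norm of $R_l$ in the coordinates given by $Q^{(i)}$. Put
\[
q_i(\lambda)=\max_l\bigl(\log\|R_l\|_i+l\lambda\bigr).
\]
By~\eqref{chain} we have $q_i-AT\Delta\le q_{i+1}\le q_i$. If $i$ is marked, the local degree of $v_i$ over $F_0$ is at least $\mu$. So $R$ has at least $\mu$ roots of absolute value $|P|_{v_i}$ over the completion of $F_0$, counted with multiplicities. In other words, the slope of $q_i$ jumps by at least $\mu$ at $\log|P|_{v_i}$. This point lies within $L$ of $\lambda_i$.

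\smallskip
\emph{Step 4: conclusion.} Lemma~\ref{convex} gives
\[
2^{-n}M\mu\le2B+2MAT/\nu .
\]
By~\eqref{heavy} and the choice of $M$, we have $2B\le2^{-n-1}M\mu$. Hence $\nu\le2^{n+2}AT/\mu$.

If $h\ge2$, then $A\le c\Lambda^{n-1}d^n$, and~\eqref{heavy} gives $\nu\le c\Lambda^{n-1}T$. If $h=1$, then $A\le cD^n$, and~\eqref{heavycurve} gives $\nu\le cD^n$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{principal}]
Fix $\Lambda=\max(2,\lceil8c_1\rceil)$ and an integer $j_0\ge0$. Let $K$ be the supremum of
\[
(5/2-s)^2\,\nu(D,s)/D^n
\]
over $2\le s<5/2$ and $D\in\{1,\Lambda,\dots,\Lambda^{j_0}\}$. It is finite by Lemma~\ref{finite}. The terms with $D=1$ are at most $c$ by Lemma~\ref{linear}.

For $D=\Lambda d$, apply Proposition~\ref{recursion} with $\delta=(5/2-s)/4$. We have $\nu(d,s+2\delta)\le Kd^n/(2\delta)^2$ and $H\le c(1+K)D^n\delta^{-2}$. Therefore
\[
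(4\delta)^2\,\frac{\nu(D,s)}{D^n}\le\max\Bigl(c,\ \frac{4c_1K}{\Lambda},\ \frac{c\,\delta}{D}\log^2\frac{c(1+K)D^n}{\delta^2}\Bigr)\le\max\Bigl(\frac K2,\ c\log^2(2+K)\Bigr).
\]
It follows that $K\le c$, independently of $j_0$. This proves the theorem when $d$ is a power of $\Lambda$. The general case follows because $\nu(d,2)$ is non-decreasing in $d$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Orbits with \'etale reduction}

\begin{theorem}\label{padic}
Let $\mathfrak o$ be the ring of integers of a finite extension of $\mathbb Q_p$. Let $\mathcal X$ be a locally closed subscheme of a projective space over $\mathfrak o$, smooth of relative dimension $n$. Let $\mathcal U\subset\mathcal X$ be open, and let $f:\mathcal U\to\mathcal X$ be \'etale. Then there are $m$ and $C$ such that the conclusion of Theorem~\ref{main} holds for all forms $P$ over $\K$ and all points $x$ whose orbit stays in $\mathcal U(\mathfrak o)$.
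\end{theorem}

\begin{proof}
We follow~\cite{BGT}. The number $k_0$ of residue classes in $\mathcal X(\mathfrak o)$ is finite. After $k_0$ steps, the orbit visits only periodic classes.

Consider a periodic class. Choose algebraic \'etale coordinates $u$ vanishing at its reduction, and put $u=\pi y$, where $\pi$ is a uniformizer. The return map is given by power series in $\mathfrak o[[u]]$, with constant terms divisible by $\pi$ and with invertible linear part. In the coordinates $y$, it belongs to $\mathfrak o\langle y\rangle^n$ and reduces to an invertible affine map. So one of its iterates is congruent to the identity modulo $\pi$.

If $\|\sigma-1\|\le\varepsilon<1$, then $\|\sigma^p-1\|\le\max(\varepsilon/p,\varepsilon^p)$. Hence there is $m$ such that, on every periodic class, $f^m$ is given by a map $\varphi$ within $p^{-6}$ of the identity.

On each class, one of the homogeneous coordinates is a unit. For the functions $x_i$ of Subsection~\ref{framework} we take the $y_i$ and the corresponding affine coordinates. These functions and the $\varphi_i$ are algebraic over $\K(y)$. For $k_0\le j<k_0+m$, the sequence $k\mapsto P(f^{j+mk}(x))$ is then, up to non-zero factors, of the form $G_y(k)$ with $G\in V_d$. By Theorem~\ref{principal}, it vanishes identically or has at most $Cd^n$ zeros.
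\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Apply Theorem~\ref{padic} over $\Z_2$, with $\mathcal X=\mathbb A^n$ and with $\mathcal U$ the locus where the Jacobian is invertible. In its proof we have $k_0=2^n$, and we may take $m=2^5\,(2^n)!\,|\mathrm{AGL}_n(\mathbb F_2)|$. On the class of $a\in\Z^n$, the map $\varphi(y)=(f^m(a+2y)-a)/2$ is polynomial of degree at most $(\deg f)^m$. So $\deg Z\le(\deg f)^{mn^2}$, and the constant of Theorem~\ref{principal} is bounded in terms of $n$ and $\deg f$.
\end{proof}

\subsection{Complex varieties}

We use Cassels' theorem~\cite{Ca}: every finitely generated subring of $\C$ embeds in $\Z_p$ for some prime $p$. We also use the fact that an embedding in $\C_p$ of a finitely generated subfield of $\C$ extends to $\C$.

\begin{proof}[Proof of Theorem~\ref{main}]
(a) An \'etale map preserves the smooth locus and induces an \'etale self-map of the reduced singular locus. Repeating this, we find a smooth, equidimensional, locally closed subvariety that contains $x$ and on which $f$ is an \'etale self-map. Taking the product with the identity map of an affine space, we may suppose that its dimension is $n$.

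This variety, the map and the point have a model over a finitely generated subring of $\C$, for which the variety is smooth and the map is \'etale. Embed this ring in $\Z_p$, extend the embedding to $\C\to\C_p$, and apply Theorem~\ref{padic}.

(b) Let $E$ be the field of definition over which $x$ is generic. Over a finitely generated ring with fraction field $E$, choose a smooth model $\mathcal X$ of a dense open subset of $X$, and an open $\mathcal U\subset\mathcal X$ such that $f:\mathcal U\to\mathcal X$ is \'etale. We may assume that all fibres of $\mathcal X$ and $\mathcal U$ are non-empty and geometrically irreducible. Embed the ring in $\Z_p$.

We now argue as in~\cite{Am}, using the following theorem of Hrushovski (see \cite[Theorem~0.1]{Va}). On a geometrically irreducible variety over a finite field, a geometrically irreducible correspondence with dominant projections meets the graph of every sufficiently high power of Frobenius. Apply this to the graph of $f$ on the special fibre of $\mathcal U$. We get a point $a\in\mathcal U(\mathbb F_q)$, for some power $q$ of $p$, such that $f(a)$ is a Frobenius conjugate of $a$. The whole orbit of $a$ then consists of conjugates of $a$, and so it stays in $\mathcal U$.

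Let $\mathfrak o$ be the unramified extension of $\Z_p$ with residue field $\mathbb F_q$. The residue class of $a$ in $\mathcal U(\mathfrak o)$ is a $p$-adic ball, in which each proper subvariety is nowhere dense. Since $E$ is countable, Baire's theorem gives a point $x'$ of this ball that is generic over $E$. The embedding of $E$ extends to an embedding $\C\to\C_p$ that sends $x$ to $x'$. Theorem~\ref{padic} applies to $x'$.
\end{proof}

\subsection{Subvarieties and interpolation}

\begin{proof}[Proof of Corollary~\ref{dense}]
(i) Let $X_j$ be the Zariski closure of $\{f^{j+mk}(x):k\ge0\}$. We have $\dim X_{j+1}\le\dim X_j$ and $X=X_j\cup\dots\cup X_{j+m-1}$. Hence $X_j=X$ for every $j$. So no progression occurs in Theorem~\ref{main} unless $P$ vanishes on $X$.

(ii) Put $d=\lceil(n!\deg Y)^{1/r}\rceil$. By~\eqref{hilbert},
\[
H_Y(d)\le(d+1)^{n-r}\deg Y<(d+1)^n/n!\le H_X(d).
\]
So some hypersurface of degree $d$ contains $Y$ and not $X$, and we apply (i).

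(iii) We use matroid partitions, as Nagel and Trok~\cite{NT} do for Segre's regularity bound. Let $C\ge1$ be an integer for which (i) holds. Let $\Sigma$ be a set of $N$ points of the orbit, and put $d_0=\lceil N^{1/n}\rceil$. For $\Sigma'\subset\Sigma$, let $\rk\Sigma'$ be the number of conditions that $\Sigma'$ imposes on the forms of degree $d_0$.

For non-empty $\Sigma'$, choose the integer $e\ge0$ with $Ce^n<|\Sigma'|\le C(e+1)^n$. Then $e\le d_0$, and a form of degree $e$ that vanishes on $\Sigma'$ vanishes on $X$. Hence
\[
\rk\Sigma'\ge H_X(e)\ge|\Sigma'|/(n!\,C).
\]

Fix $a\in\Sigma$, and put $b=2\,n!\,C$. Consider the matroid on $\Sigma\setminus\{a\}$ with rank function $\rk_a\Sigma'=\rk(\Sigma'\cup\{a\})-1$. Since two distinct points impose independent conditions, the last inequality gives $|\Sigma'|\le b\rk_a\Sigma'$ for all $\Sigma'$. By Edmonds' theorem~\cite{Ed}, a matroid with this property is a union of $b$ independent sets.

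For each of these sets, some form of degree $d_0$ vanishes on the set and not at $a$. The product of these forms has degree $bd_0$. It vanishes on $\Sigma\setminus\{a\}$ and not at $a$. As $a$ is arbitrary, $\Sigma$ imposes independent conditions in every degree $d\ge bd_0$.
\end{proof}

\end{document}
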